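\documentclass[12pt,twoside,a4paper,reqno]{amsart}
\usepackage[a4paper,width=160mm,top=25mm,bottom=30mm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Lee-Yang Property and Triviality for Lattice Bosons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Scaling limits of Ising and XY models in high dimensions are known to be Gaussian because of the tree diagram bound, whose proofs rest on Griffiths inequalities. We prove a tree diagram bound for the Bose-Hubbard model, for any graph, repulsion, temperature and external potential. Combined with the Lee-Yang property, it shows that the order parameter has only Gaussian parabolic scaling limits up to the edges of any Mott lobe in dimension $d\geq 3$. For hard-core bosons in a staggered potential, Gaussian behavior holds uniformly over the phase of finite susceptibility, for $d\geq 4$ in the ground state and for $d\geq 5$ at positive temperature. The main tool is an inequality for perfect matchings of an arbitrary weighted bipartite graph.
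\end{abstract}

\section{Overview}

Aizenman \cite{A} and Fr\"ohlich \cite{F} proved that Ising and $\phi^4$ models in dimension $d>4$, with one or two components, have only Gaussian (``trivial'') scaling limits from the high temperature side. Their key estimate, the tree diagram bound, controls the fourth cumulant by a sum of products of four two-point functions. The fourth cumulant is all that matters when the generating function has the Lee-Yang property of having only pure imaginary zeros \cite{Ne}.

Here we treat the corresponding problem for a gas of interacting quantum particles. Fisher, Weichman, Grinstein and Fisher \cite{FWGF} predicted that the transition of lattice bosons from a Mott insulator to a superfluid is governed by a Gaussian theory for $d>2$ when it is driven by the density, and for $d>3$ when it occurs at fixed density with particle-hole symmetry. At positive temperature the threshold should be $d>4$.

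We prove Gaussian behavior, from the uncondensed side, in these three ranges of $d$. The first case (Theorem \ref{mott}) is obtained for the Bose-Hubbard model at any strength of the repulsion, and includes the physical dimension $d=3$. The other two (Theorem \ref{stag}) are obtained for the optical lattice model of \cite{ALSSY}. No small parameter is involved. We do not treat the marginal dimensions, and we do not identify the limiting covariance.

Both theorems come from a tree diagram bound for bosons (Theorem \ref{BH}). That in turn comes from a purely combinatorial statement (Theorem \ref{tree}), proved by rearranging three perfect matchings. It requires no monotonicity of correlations and no symmetry of the weights.

\section{Introduction}

The tree diagram bound was derived in \cite{A} from random currents and in \cite{F} from a random walk expansion; see also the skeleton inequalities of \cite{BFS}. A logarithmic improvement gives triviality in the marginal dimension for the Griffiths-Simon class \cite{ADC, P}. Mean-field behavior is also known for the transverse field Ising model in high dimensions \cite{Bj}, which is a classical ferromagnet in space-time. In the proofs of the tree diagram bound one removes a path or a cluster from the system, and then uses a Griffiths inequality to compare what remains with the original system. We know of no such comparison for bosons with a general chemical potential.

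We now define the model. Let $\Lambda$ be a finite set, $t=(t_{xy})$ a symmetric matrix with $t_{xy}\geq 0$ and $t_{xx}=0$, and let $\mu_x\in\mathbb{R}$ and $U\in(0,\infty]$. The Bose-Hubbard Hamiltonian is
\begin{equation}
H=-\sum_{x,y}t_{xy}a_x^*a_y+\sum_x\Big(\frac U2 n_x(n_x-1)-\mu_xn_x\Big),\qquad n_x=a_x^*a_x .  \label{H}
\end{equation}
For $U=\infty$ (hard-core bosons) the $U$ term is dropped and all operators are compressed to the subspace where every $n_x\leq 1$. For $0\leq\tau_1<\dots<\tau_n<\beta$ the Schwinger functions are
\begin{equation*}
\langle A_1(\tau_1)\cdots A_n(\tau_n)\rangle=\frac{\Tr\big(e^{-(\beta-\tau_n)H}A_ne^{-(\tau_n-\tau_{n-1})H}\cdots A_1e^{-\tau_1H}\big)}{\Tr e^{-\beta H}},
\end{equation*}
and they are extended symmetrically to other orderings. Points of the space-time $\Lambda\times(\mathbb{R}/\beta\mathbb{Z})$ are written $u=(x,\tau)$. The symbol $\int$ includes the sum over $x$, and $(\cdot,\cdot)$ is the associated inner product. The order parameter is $\phi=a+a^*$. For bounded measurable $f$ we put $a(f)=\int f(x,\tau)a_x(\tau)$, and likewise for $a^*$ and $\phi$. Let
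\begin{equation*}
G(u,v)=\langle a^*(u)a(v)\rangle,\qquad f_{\rm in}(v)=\int f(u)G(u,v)\,du,\qquad f_{\rm out}(v)=\int G(v,u)f(u)\,du .
\end{equation*}
The kernel $G$ need not be symmetric. Finally, set
\begin{equation*}
F_f(z)=\sum_{n\geq 0}\frac{z^n}{n!}\langle\phi(f)^n\rangle,\qquad \sigma_f^2=2(f,Gf),\qquad D(f)=2(f,Gf)^2-\langle a^*(f)^2a(f)^2\rangle .
\end{equation*}
Since $H$ conserves the particle number, the second and fourth cumulants of $\phi(f)$ are $\sigma_f^2$ and $-6D(f)$.

\begin{theorem}
\label{BH}Let $\beta<\infty$ and $f\geq 0$. Then
\begin{equation}
0\leq D(f)\leq
\begin{cases}
\displaystyle 6U\int f_{\rm in}^2\,f_{\rm out}^2, & U<\infty,\\[3mm]
\displaystyle 12\int f_{\rm in}\,(tf_{\rm in}+f)\,f_{\rm out}^2, & U=\infty,
\end{cases}
\label{treeBH}
\end{equation}
where $t$ acts on the space variable. Moreover $F_f$ is entire, its zeros are pure imaginary, and
\begin{equation}
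\big|F_f(z)-e^{\sigma_f^2z^2/2}\big|\leq\tfrac14D(f)\,|z|^4e^{\sigma_f^2|z|^2/2},\qquad z\in\mathbb{C}.  \label{gauss}
\end{equation}
\end{theorem}

\begin{remark}
Formal first order perturbation theory gives $2U\int f_{\rm in}^2f_{\rm out}^2$ for $D(f)$. So (\ref{treeBH}) says that three times the first Feynman diagram, drawn with the exact propagator, is an upper bound at every coupling.
\end{remark}

Section \ref{Sec:match} contains the inequality for matchings and the facts about zeros that we need. In Section \ref{Sec:disc} we approximate (\ref{H}) by monomer-dimer systems, and in Section \ref{Sec:pf} we deduce Theorem \ref{BH}. Scaling limits are studied in Section \ref{Sec:lim}.

\section{Perfect matchings and the Lee-Yang property\label{Sec:match}}

Consider a finite bipartite graph with black and white vertices and edge weights $w_{uv}\geq 0$. Its vertex set consists of a set $V$ and four further vertices: $x_1,x_2$, which are black, and $y_1,y_2$, which are white. The weight $w(M)$ of a matching is the product of its edge weights. For a list $S$ of vertices, in which repeated entries cancel in pairs, let $\mathcal{M}(S)$ be the set of matchings that cover exactly the symmetric difference $V\triangle S$. Let $Z(S)$ be their total weight. We assume $Z(\emptyset)>0$ and write $[S]=Z(S)/Z(\emptyset)$.

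\begin{theorem}
\label{tree}Let $D=[x_1y_1][x_2y_2]+[x_1y_2][x_2y_1]-[x_1x_2y_1y_2]$. Then
\begin{equation}
0\leq D\leq 2\sum_{v}\,[vy_1][vy_2]\sum_{\{u,u'\}}w_{uv}w_{u'v}\,[x_1x_2uu'],  \label{treeM}
\end{equation}
where $v$ runs over the white vertices of $V$, and $\{u,u'\}$ over unordered pairs of distinct black vertices, $x_1$ and $x_2$ included. For every such pair,
\begin{equation}
[x_1x_2uu']\leq[x_1u][x_2u']+[x_1u'][x_2u].  \label{leb}
\end{equation}
\end{theorem}

\begin{remark}
Exchanging two matchings along an alternating path is a classical device \cite{HL, JS, KRS, McQ}, and the inequalities $D\geq 0$ and (\ref{leb}) are routine consequences of it. See \cite{Geo} for recent work on geometric correlation inequalities for dimer and quantum XY models. What we add is the upper bound in (\ref{treeM}). As in \cite{A, F}, it comes from decomposing at a point where two paths meet.
\end{remark}

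\begin{proof}[Proof of Theorem \ref{tree}]
If $M\in\mathcal{M}(S)$ and $M'\in\mathcal{M}(S')$, then $M\triangle M'$ consists of disjoint alternating cycles and paths, and the endpoints of the paths are the elements of $S\triangle S'$. To \emph{switch} one of these paths $P$ is to replace $(M,M')$ by $(M\triangle P,M'\triangle P)$. This preserves both $w(M)w(M')$ and $M\triangle M'$.

Suppose $S$ and $S'$ partition $\{x_1,x_2,y_1,y_2\}$. We say that $(M,M')$ has type I, II or III according as $x_1$ is joined to $y_1$, $y_2$ or $x_2$. A path has odd length exactly when its ends have different colors, and also exactly when they are covered by the same matching. Hence the possible types are I and II when $S'=\emptyset$, I and III when $S'=\{x_2,y_2\}$, and II and III when $S'=\{x_2,y_1\}$. Switching the path that does not contain $x_1$ shows that each type has the same total weight in its two occurrences. Therefore
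\begin{equation}
D\,Z(\emptyset)^2=2W,  \label{W}
\end{equation}
where $W$ is the weight of the pairs $(A,B)\in\mathcal{M}(x_1y_1)\times\mathcal{M}(x_2y_2)$ of type III. In particular $D\geq 0$. If $u,u'\in V$, we obtain (\ref{leb}) by applying this with $y_1,y_2$ replaced by leaves attached to $u,u'$ with weight one. Otherwise (\ref{leb}) is an equality, since $[x_ix_i]=1$ and $[x_1x_2]=0$.

For the upper bound, take $(A,B)$ of type III and a third matching $C\in\mathcal{M}(\emptyset)$. Let $P$ be the path of $A\triangle C$ from $x_1$ to $y_1$, and $Q$ the path of $A\triangle B$ from $x_2$ to $x_1$. Both end edges of $P$ are in $A$, so every vertex of $P$ is matched by $A$ along $P$. The path $Q$ starts outside $P$ and ends on it. Let $v$ be its first vertex on $P$ and $u$ the preceding one. The edge $uv$ is not in $A$, because $u\notin P$, so it is in $B$. Since $Q$ crosses edges of $B$ from black to white, $v$ is white. It is covered by both $A$ and $B$, so $v\in V$. Let $u'$ be its partner in $A$. Then $u'\neq u$, and $u'$ precedes $v$ on $P$.

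Let $Q_0$ be the part of $Q$ from $x_2$ to $u$, which has no edges if $u=x_2$. Let $P_0$ be the part of $P$ from $v$ to $y_1$. These two paths are vertex-disjoint. Delete $u'v$ from $A$ and $uv$ from $B$, and switch $Q_0$. This gives
\begin{equation*}
A_1=(A\setminus\{u'v\})\triangle Q_0\in\mathcal{M}(x_1x_2uu'vy_1),\qquad B_1=(B\setminus\{uv\})\triangle Q_0\in\mathcal{M}(vy_2).
\end{equation*}
On the vertices of $P_0$ the matching $A_1$ agrees with $A$, except that $v$ is now uncovered. Thus $P_0$ is a component of $A_1\triangle C$. Switching it gives
\begin{equation*}
A_2=A_1\triangle P_0\in\mathcal{M}(x_1x_2uu'),\qquad C_2=C\triangle P_0\in\mathcal{M}(vy_1),
\end{equation*}
and $w(A)w(B)w(C)=w_{uv}w_{u'v}\,w(A_2)w(B_1)w(C_2)$.

The data $(v,\{u,u'\},A_2,B_1,C_2)$ determine $(A,B,C)$. Indeed, $P_0$ is the component of $y_1$ in $A_2\triangle C_2$, which recovers $A_1$ and $C$. Then $Q_0$ is the component of $x_2$ in $A_1\triangle B_1$, and its other end tells which element of the pair is $u$. This recovers $A$ and $B$. Summing over triples,
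\begin{equation*}
W\,Z(\emptyset)\leq\sum_v\sum_{\{u,u'\}}w_{uv}w_{u'v}\,Z(x_1x_2uu')Z(vy_1)Z(vy_2),
\end{equation*}
which with (\ref{W}) is (\ref{treeM}).
\end{proof}

To pass from the fourth cumulant to all the others we use two known results.

\begin{theorem}[Heilmann and Lieb \cite{HL}]
\label{HL}On a finite graph with nonnegative edge weights, the sum over all matchings $\sum_Mw(M)\prod_{v\text{ not covered by }M}z_v$ is nonzero when $\Re z_v>0$ for all $v$.
\end{theorem}

The second is a version for polynomials of the product estimates of Newman \cite{Ne}, and of the closure of the Lee-Yang class proved by Newman and Wu (Theorem 7 of \cite{NW}). We give the short argument, since our generating functions are not assumed to come from probability measures.

\begin{proposition}
\label{closure}Let $p_M$ be even polynomials with $p_M(0)=1$ and only pure imaginary zeros. Suppose that they converge coefficient by coefficient to a formal series $F(z)=1+c_1z^2+c_2z^4+\cdots$. Then $F$ is entire, has only pure imaginary zeros, and
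\begin{equation*}
|F(z)|\leq e^{c_1|z|^2},\qquad \big|F(z)-e^{c_1z^2}\big|\leq\tfrac12(c_1^2-2c_2)\,|z|^4e^{c_1|z|^2}.
\end{equation*}
\end{proposition}

\begin{proof}
We have $p_M(z)=\prod_j(1+\alpha_jz^2)$ with $\alpha_j>0$. For this polynomial $c_1=\sum\alpha_j$ and $c_1^2-2c_2=\sum\alpha_j^2$. It satisfies the first inequality since $|1+\zeta|\leq e^{|\zeta|}$. It satisfies the second, as one sees by replacing the factors one at a time and using $|e^\zeta-1-\zeta|\leq\frac12|\zeta|^2e^{|\zeta|}$. The first inequality makes the sequence $p_M$ locally bounded. So it converges locally uniformly, and Hurwitz's theorem applies.
\end{proof}

\section{Discrete time bosons\label{Sec:disc}}

Perfect matchings were used to represent Trotter approximations of spin-$\frac12$ ferromagnets by Bravyi and Gosset \cite{BG}. We use a direct encoding of world lines, in which the repulsion comes from giving each space-time site a finite number of slots.

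Let $M$ be a large integer, $\varepsilon=\beta/M$, and $m=\lceil 1/(\varepsilon U)\rceil$, with $m=1$ if $U=\infty$. Put $h=t+\operatorname{diag}(\mu_x)$ and $K=I+\varepsilon h$, which has nonnegative entries for small $\varepsilon$. A \emph{slot} is a triple $s=(x,j,i)\in\Lambda\times(\mathbb{Z}/M\mathbb{Z})\times\{1,\dots,m\}$. The set $V$ has a white vertex $s^-$ and a black vertex $s^+$ for each slot. There is an \emph{idle} edge $s^+s^-$ of weight $1$, and there is an edge of weight $K_{xy}/m$ from $(x,j,i)^+$ to each $(y,j+1,i')^-$. The idle edges form a perfect matching, so $Z(\emptyset)>0$.

For functions $f,g$ on space-time let $f_j(x)=\int_{j\varepsilon}^{(j+1)\varepsilon}f(x,\tau)d\tau$, and similarly for $g$. Let $\mathcal{Z}_M(f,g)$ be the sum over all matchings of $V$, where an uncovered $(x,j,i)^-$ has weight $f_j(x)/\sqrt m$ and an uncovered $(x,j,i)^+$ has weight $g_j(x)/\sqrt m$. Call a slot \emph{occupied} if its idle edge is absent. A matching is then a family of disjoint world lines, which begin at the uncovered white vertices and end at the uncovered black ones.

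\begin{proposition}
\label{trotter}As $M\to\infty$, the coefficient of $z^k$ in $\mathcal{Z}_M(zf,zg)/\mathcal{Z}_M(0,0)$ converges to $\langle(a^*(f)+a(g))^k\rangle/k!$. For $k=2$, the derivatives of this coefficient with respect to $g_j(x)$ and $f_j(x)$ are $f_{\rm in}(x,j\varepsilon)+o(1)$ and $g_{\rm out}(x,j\varepsilon)+o(1)$, uniformly in $x$ and $j$.
\end{proposition}

\begin{proof}
Realize the finite-particle vectors of the full Fock space as polynomials in $(\zeta_x)_{x\in\Lambda}$, with $a_x^*=\zeta_x$ and $a_x=\partial/\partial\zeta_x$. Represent the set of occupied slots in one time layer by a square-free monomial in variables $\zeta_{x,i}$. Let $\iota$ substitute $\zeta_x=m^{-1/2}\sum_i\zeta_{x,i}$ and then discard the monomials that are not square-free. Let $\pi$ substitute $\zeta_{x,i}=m^{-1/2}\zeta_x$, and let $\Gamma$ substitute $\sum_yK_{xy}\zeta_y$ for $\zeta_x$. The operator
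\begin{equation*}
\iota\,e^{f_{j+1}\cdot a^*}\,\Gamma\,e^{g_j\cdot a}\,\pi
\end{equation*}
replaces each $\zeta_{x,i}$ by $g_j(x)/\sqrt m+\sum_{y,i'}K_{xy}\zeta_{y,i'}/m$, multiplies by $\prod_{y,i'}(1+f_{j+1}(y)\zeta_{y,i'}/\sqrt m)$, and keeps the square-free terms. It is therefore the transfer matrix from layer $j$ to layer $j+1$. Also
\begin{equation*}
\Pi:=\pi\iota=\prod_x r(n_x),\qquad r(n)=\prod_{i=0}^{n-1}\Big(1-\frac im\Big),
\end{equation*}
which has finite rank. By cyclicity of the trace,
\begin{equation}
\mathcal{Z}_M(f,g)=\Tr\prod_j\big(\Gamma\,e^{g_j\cdot a}\,\Pi\,e^{f_j\cdot a^*}\big),  \label{trace}
\end{equation}
with later times on the left.

If $U=\infty$, then $\Pi$ is the projection on the hard-core subspace. There $\Pi\Gamma\Pi=1-\varepsilon H+O(\varepsilon^2)$, and the claims follow from the product formula for matrices.

If $U<\infty$, then $1/m=\varepsilon U+O(\varepsilon^2)$. So $\Gamma\Pi=1-\varepsilon H+O(\varepsilon^2)$ on each of the finite-dimensional sectors of fixed particle number, and there $(\Gamma\Pi)^j-e^{-j\varepsilon H}\to 0$ uniformly in $j\leq M$. The coefficient of $z^k$ in (\ref{trace}) is a sum over placements of $k$ operators $a$ or $a^*$. In a fixed sector, the placements with two operators in the same layer contribute $O(\varepsilon)$, and the others converge to the time-ordered integral. To sum over sectors, note that $0\leq r(n)\leq e^{-n(n-1)/2m}$. Hence on the $N$-particle sector $\|\Pi\|\leq e^{\varepsilon(CN-cN^2)}$ and $\|\Gamma\|\leq e^{C\varepsilon N}$, with $c,C>0$ independent of $M$. The particle number changes by at most $k$ along the product, so the trace over this sector is at most
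\begin{equation*}
C_k(N+k)^{k/2}\exp\big(2C\beta(N+k)-c\beta(N-k)_+^2\big).
\end{equation*}
This is summable in $N$, and dominated convergence applies. The same argument, with one operator held at a fixed layer, gives the statement about derivatives.
\end{proof}

Since all weights are nonnegative, the proposition also shows that $G\geq 0$.

\section{Proof of Theorem \ref{BH}\label{Sec:pf}}

Fix $f\geq 0$ and let $p_M(z)=\mathcal{Z}_M(zf,zf)/\mathcal{Z}_M(0,0)$. This polynomial is even, as $V$ has equally many black and white vertices. It has only pure imaginary zeros by Theorem \ref{HL}; vanishing weights are allowed by Hurwitz's theorem, since $p_M(0)=1$. By Proposition \ref{trotter} its coefficients converge to those of $F_f$, for which $c_1=\sigma_f^2/2$ and $c_1^2-2c_2=D(f)/2$. Proposition \ref{closure} now gives everything except (\ref{treeBH}).

Add black vertices $x_1,x_2$, each joined to every $(x,j,i)^-$ with weight $f_j(x)/\sqrt m$. Add white vertices $y_1,y_2$, joined to every $(x,j,i)^+$ with the same weights. Each $[x_ky_l]$ is then the coefficient of $z^2$ in $p_M$, and $[x_1x_2y_1y_2]$ is four times the coefficient of $z^4$. Thus the quantity $D=D_M$ of Theorem \ref{tree} converges to $D(f)$, and $D(f)\geq 0$.

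We first remove the idle edges from the bound (\ref{treeM}). Fix $v=s^-$, and let $R(v)$ be the part of the inner sum in which neither $u$ nor $u'$ is $s^+$. In a matching from $\mathcal{M}(x_1x_2us^+)$ the vertex $v$ has a partner $u''\notin\{u,s^+\}$. Replacing the edge $u''v$ by the idle edge $s^+v$ yields an element of $\mathcal{M}(x_1x_2uu'')$, injectively for given $u''$. Hence
\begin{equation*}
[x_1x_2us^+]\leq\sum_{u''\notin\{u,s^+\}}w_{u''v}[x_1x_2uu''],
\end{equation*}
and the pairs containing $s^+$ contribute at most $2R(v)$. Using (\ref{leb}) to bound $R(v)$, we get
\begin{equation}
D_M\leq 6\sum_{v=s^-}[vy_1][vy_2]\sum_{\substack{u\neq u'\\ u,u'\neq s^+}}w_{uv}[x_1u]\;w_{u'v}[x_2u'],  \label{DM}
\end{equation}
where the inner sum is now over ordered pairs. By the second part of Proposition \ref{trotter} and the symmetry among the $m$ slots at a site, for $s=(x,j,i)$ we have
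\begin{equation*}
\sqrt m\,[x_ks^+]=f_{\rm in}(x,j\varepsilon)+o(1),\qquad \sqrt m\,[s^-y_k]=f_{\rm out}(x,j\varepsilon)+o(1),
\end{equation*}
uniformly in $s$. The functions $f_{\rm in}$ and $f_{\rm out}$ are continuous in time.

Let $U<\infty$. Drop the restriction $u\neq u'$. Since $K=I+O(\varepsilon)$ and $f_j=O(\varepsilon)$, the inner sum in (\ref{DM}) is at most $(f_{\rm in}^2+o(1))/m$, evaluated at $(x,j\varepsilon)$. The $m$ slots at $(x,j)$ therefore contribute at most $6(f_{\rm in}^2f_{\rm out}^2+o(1))/m$. As $1/m\leq\varepsilon U$, summing over $(x,j)$ gives the first bound in (\ref{treeBH}).

Let $U=\infty$, so that $m=1$. Among the edges at $v$ that appear in (\ref{DM}), the one from $(x,j-1,1)^+$ has weight $1+O(\varepsilon)$ and all others have weight $O(\varepsilon)$. Because $u\neq u'$, the inner sum equals
\begin{equation*}
2f_{\rm in}(x,j\varepsilon)\Big(\varepsilon\sum_yt_{xy}f_{\rm in}(y,j\varepsilon)+f_j(x)\Big)+o(\varepsilon),
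\end{equation*}
where the term $f_j(x)$ comes from $u=x_1$ or $u'=x_2$. Summing over $(x,j)$ gives the second bound. \qed

\section{Superfluid-insulator transitions\label{Sec:lim}}

\subsection{A criterion for triviality}

From now on $\Lambda$ is the torus $(\mathbb{Z}/\ell\mathbb{Z})^d$, the matrix $t$ is its adjacency matrix, and $\mu_x$ has period $p$ in each direction, where $p$ divides $\ell$. Let $B=\{1,\dots,L\}^d\times[0,T)$, where $T\leq\beta$ and $L\leq\ell$ is a multiple of $p$. Its volume is $|B|=L^dT$. The covariance of $\phi$ is $S(u,v)=G(u,v)+G(v,u)$. As in \cite{ADC}, we normalize the field by its variance on the box,
\begin{equation*}
\Sigma_B=\langle\phi(1_B)^2\rangle=(1_B,S1_B).
\end{equation*}

We recall the spectral representation of $S$. Let $A=\sum_x\psi_x\phi_x$ with $\psi$ real, and let $E_k$ be the eigenvalues of $H$. For $\omega\in(2\pi/\beta)\mathbb{Z}$,
\begin{equation}
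\int_0^\beta e^{i\omega\tau}\langle A(0)A(\tau)\rangle d\tau=\sum_{k,l}|A_{kl}|^2\,\frac{e^{-\beta E_l}-e^{-\beta E_k}}{\Tr e^{-\beta H}}\,\frac{E_k-E_l}{(E_k-E_l)^2+\omega^2},  \label{spec}
\end{equation}
where for $\omega=0$ the terms with $E_k=E_l$ are read as limits. The right side is nonnegative, is largest at $\omega=0$, and is at most $\langle[A,[H,A]]\rangle/\omega^2$. Since $H$ and $\phi_x$ are real symmetric in the occupation basis, $S$ is even in time and symmetric in the two sites. It is therefore positive semidefinite.

\begin{proposition}
\label{crit}Let $J=UI$ if $U<\infty$ and $J=t$ if $U=\infty$, and set
\begin{equation*}
\eta=|B|^{-2}\big(1_B,(GJG+G)1_B\big).
\end{equation*}
There is $C=C(d,p)$ such that for $0\leq f\leq 1_B$ and $z\in\mathbb{C}$,
\begin{equation}
\Big|F_f\Big(\frac z{\sqrt{\Sigma_B}}\Big)-\exp\Big(\frac{\sigma_f^2z^2}{2\Sigma_B}\Big)\Big|\leq C\eta\,|z|^4e^{|z|^2/2}.  \label{main}
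\end{equation}
\end{proposition}

\begin{proof}
The kernel $S$ is invariant under translations in $(p\mathbb{Z})^d\times\mathbb{R}$. By Cauchy-Schwarz, $(1_{B'},S1_{B''})\leq\Sigma_B$ for any two such translates $B',B''$ of $B$. Fix a point $v$, and let $\xi$ range over those translations that lie in $[0,L)^d\times[0,T)$. All the boxes $B+\xi$ are contained in a union $\tilde B$ of $2^{d+1}$ translates of $B$. The points $v+\xi$ form a set of measure $|B|/p^d$, contained in $2^d$ translates of $B$. Since $S\geq 0$ pointwise, $S1_B(v)=S1_{B+\xi}(v+\xi)\leq S1_{\tilde B}(v+\xi)$. Averaging over $\xi$ gives
\begin{equation*}
\max(f_{\rm in},f_{\rm out})\leq S1_B\leq 2^{2d+1}p^d\,\Sigma_B/|B| .
\end{equation*}
Apply this to one factor $f_{\rm in}$ and one factor $f_{\rm out}$ in (\ref{treeBH}). The result is $D(f)\leq C\eta\Sigma_B^2$. As $\sigma_f^2\leq\Sigma_B$, (\ref{main}) follows from (\ref{gauss}).
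\end{proof}

\begin{remark}
\label{wick}Take any sequence of models and boxes along which (\ref{main}) holds with $\eta\to 0$. The cumulants of order at least three of $\phi(f)/\sqrt{\Sigma_B}$ then tend to zero, uniformly in $0\leq f\leq 1_B$. By polarization and linearity, so do the joint cumulants for bounded test functions of either sign supported in $B$. The covariances stay bounded, and the variance for $f=1_B$ is one. Thus every subsequential limit of the rescaled Schwinger functions is nonzero and obeys Wick's rule. This is what we mean by a Gaussian scaling limit.
\end{remark}

We will also use that (\ref{main}) passes to any limit in which the Schwinger functions converge, because $|F_f(z)|\leq e^{\sigma_f^2|z|^2/2}$.

\subsection{The edges of a Mott lobe}

Let $\mu_x=\mu+\nu_x$, with $\nu$ a fixed periodic potential.

\begin{definition}
An interval $(\mu_-,\mu_+)$ is a Mott interval if there is $N$ such that, for every $\mu$ in it, all ground states of $H$ have $N$ particles.
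\end{definition}

By the Perron-Frobenius theorem the ground state $\Omega$ is then unique, and it does not depend on $\mu$. For $\mu$ in the \emph{closed} interval we consider the Schwinger functions of $\Omega$, with time ranging over $\mathbb{R}$. Mott intervals whose length stays bounded below as $\ell\to\infty$ are the cross-sections of the Mott lobes; see \cite{FFU} for their existence at large $U$. The endpoints of a maximal one are the density-driven transition points of \cite{FWGF}, where the predicted scaling is $T\asymp L^2$.

\begin{theorem}
\label{mott}Let $U\in(0,\infty]$. Let $(\mu_-,\mu_+)$ be a Mott interval of length at least $\Delta>0$, on which $\max_x|\mu_x|\leq\mu_0$. Then for all $\mu\in[\mu_-,\mu_+]$ the estimate (\ref{main}) holds in the state $\Omega$ with $\eta$ replaced by
\begin{equation*}
C(1+T)L^{-d},\qquad C=C(d,U,\Delta,\mu_0).
\end{equation*}
In particular, for $d\geq 3$ every scaling limit with $L\to\infty$ and $T=O(L^2)$ is Gaussian.
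\end{theorem}

\begin{proof}
By continuity we may assume that $\mu$ is in the open interval. For fixed $\ell$ the spectrum of $H$ is discrete and $\Omega$ is its only ground state. In the eigenfunction expansion of $G$, every term then involves an excited state. So $G$ decays exponentially in the distance on the time circle, uniformly for large $\beta$, and Proposition \ref{crit} passes to $\beta=\infty$ by dominated convergence. It remains to estimate $\eta$ in the state $\Omega$, whose energy we call $E$.

On the sectors with $N+1$ and $N-1$ particles we have $H-E\geq\gamma_+:=\mu_+-\mu$ and $H-E\geq\gamma_-:=\mu-\mu_-$, respectively. View $G$ at time difference $\tau$ as a matrix $G(\tau)$ indexed by $\Lambda$. It is positive semidefinite, and
\begin{equation}
\|G(\pm\tau)\|\leq\kappa\,e^{-\gamma_\pm\tau}\quad(\tau>0),\qquad \kappa=\sup_\psi\,\langle\Omega,(bb^*+b^*b)\Omega\rangle,  \label{decay}
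\end{equation}
where $b=\sum_x\psi_xa_x$ and $\psi$ runs over real unit vectors.

The number $\kappa$ does not depend on $\mu$, so we estimate it at the midpoint of the interval. There, with equal-time expectations in $\Omega$,
\begin{equation}
\frac\Delta2\langle bb^*+b^*b\rangle\leq\langle b(H-E)b^*+b^*(H-E)b\rangle=\langle[b,[H,b^*]]\rangle.  \label{dc}
\end{equation}
If $U=\infty$, the operators $[a_y,[H,a_x^*]]$ are bounded and vanish unless $x,y$ are equal or adjacent. So the right side is at most $C(d,\mu_0)$. If $U<\infty$, it equals $-\psi\cdot h\psi+2U\sum_x\psi_x^2\langle n_x\rangle$. To bound the density, let $x$ be a site where $\langle n_x\rangle$ takes its largest value $\rho$. Then
\begin{equation*}
0\leq\langle a_x^*(H-E)a_x\rangle=\sum_yh_{xy}\langle a_x^*a_y\rangle-U\langle n_x(n_x-1)\rangle\leq(2d+\mu_0)\rho-U(\rho^2-\rho).
\end{equation*}
Hence $U\rho\leq U+2d+\mu_0$. In both cases (\ref{dc}) gives $\kappa\leq C(d,U,\mu_0)/\Delta$.

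One of the rates $\gamma_\pm$ may be arbitrarily small, but $\gamma_++\gamma_-\geq\Delta$. If $\tau'$ lies at distance $r$ outside the interval between $0$ and $\tau$, then $\tau'$ and $\tau-\tau'$ have opposite signs and modulus at least $r$. So (\ref{decay}) gives
\begin{equation*}
\int_{\mathbb{R}}\|G(\tau')JG(\tau-\tau')\|\,d\tau'\leq\|J\|\kappa^2\Big(|\tau|+\frac2\Delta\Big).
\end{equation*}
Therefore $(1_B,(GJG+G)1_B)\leq L^dT^2\big(\|J\|\kappa^2(T+2/\Delta)+\kappa\big)$. Dividing by $|B|^2$ and applying Remark \ref{wick} completes the proof.
\end{proof}

\subsection{Hard-core bosons in a staggered potential}

Now let $U=\infty$, let $\ell$ and $L$ be even, and take $\mu_x=\lambda(-1)^{x_1+\dots+x_d}$. Aizenman, Lieb, Seiringer, Solovej and Yngvason \cite{ALSSY} showed that for $d\geq 3$ this half-filled model has Bose-Einstein condensation when $\lambda$ and $1/\beta$ are small. They also showed that correlations decay exponentially when either is large, and that the ground state is a Mott insulator for large $\lambda$.

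The particle-hole transformation fixes $\phi$ and reverses the sign of $\lambda$, as does a unit translation. So $S$ is invariant under all translations. Let $\hat S(k,\omega)$ be its Fourier transform, with $k\in(-\pi,\pi]^d$, and let $\chi_\ell=\hat S(0,0)$ be the susceptibility. We use the infrared bound proved in \cite{ALSSY} by the method of \cite{DLS}:
\begin{equation}
\hat S(k,0)\leq C(d)\,|k|^{-2}\qquad\text{for all }k\neq 0\text{ and all }\beta,\lambda,\ell.  \label{IR}
\end{equation}
By $\beta=\infty$ we mean the limit $\beta\to\infty$ at fixed $\ell$, with $\chi_\ell$ the upper limit of the susceptibilities.

\begin{theorem}
\label{stag}Let $|\lambda|\leq\lambda_0$. Suppose that $d\geq 5$ and $\beta\leq\infty$, or that $d=4$ and $\beta=\infty$. Then (\ref{main}) holds with $\eta$ replaced by
\begin{equation}
C\Big(L^{3-d}+\frac{L^{4-d}}\beta+\frac{\chi_\ell+\chi_\ell^2}{T\ell^d}\Big),\qquad C=C(d,\lambda_0).  \label{etaS}
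\end{equation}
Consequently, let $(\lambda_n,\beta_n)$ be any sequence of such parameters with $\inf_n\beta_n>0$, at each of which $\sup_\ell\chi_\ell<\infty$. If the infinite volume limit is taken first, then every scaling limit with $L_n\to\infty$ is Gaussian, whatever the time scales $T_n\leq\beta_n$.
\end{theorem}

No uniformity in $n$ is required of the susceptibility, so the parameters may approach the boundary of this phase at any speed.

\begin{proof}
Let $\beta<\infty$. Since $H$ is a sum of bounded local terms, $\|[A,[H,A]]\|\leq C\sum_x\psi_x^2$ for $A=\sum_x\psi_x\phi_x$. Applying (\ref{spec}) to sines and cosines and using (\ref{IR}), we find
\begin{equation*}
0\leq\hat S(k,\omega)\leq\frac C{|k|^2+\omega^2}\quad(k\neq 0),\qquad 0\leq\hat S(0,\omega)\leq\chi_\ell .
\end{equation*}
Since $0\leq G\leq S$ pointwise and $\|t\|=2d$,
\begin{equation*}
|B|^2\eta\leq 2d\,(1_B,S^21_B)+(1_B,S1_B)=\frac1{\beta\ell^d}\sum_{k,\omega}|\hat 1_B(k,\omega)|^2\big(2d\,\hat S^2+\hat S\big)(k,\omega).
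\end{equation*}
By Parseval's identity in time, the terms with $k=0$ contribute at most $(2d\chi_\ell^2+\chi_\ell)L^{2d}T/\ell^d$. This gives the last term of (\ref{etaS}).

For $k\neq 0$ we use $|\hat 1_B(k,\omega)|\leq T|\theta(k)|$, where $\theta$ is the Fourier transform of the indicator of $\{1,\dots,L\}^d$. Comparing the sum over $\omega$ with an integral, and recalling that $|k|$ is bounded,
\begin{equation*}
\frac1\beta\sum_\omega\big(2d\,\hat S^2+\hat S\big)(k,\omega)\leq C\Big(\frac1{|k|^3}+\frac1{\beta|k|^4}\Big).
\end{equation*}
For $0<q<d$ we have
\begin{equation*}
\frac1{\ell^d}\sum_{k\neq 0}\frac{|\theta(k)|^2}{|k|^q}\leq CL^{d+q},
\end{equation*}
as follows from $|\theta|\leq L^d$ for $|k|\leq 1/L$ and from Parseval's identity for the other $k$. Taking $q=3$ and $q=4$ and dividing by $|B|^2$ proves (\ref{etaS}) for $d\geq 5$ and $\beta<\infty$. As $\beta\to\infty$ at fixed $\ell$, the term with $q=4$ disappears and the Schwinger functions converge, so that only $d\geq 4$ is needed. The last term of (\ref{etaS}) vanishes as $\ell\to\infty$ when $\chi_\ell$ is bounded, and Remark \ref{wick} gives the final statement.
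\end{proof}

\begin{remark}
The three bounds $L^{2-d}$, $L^{3-d}$ and $L^{4-d}$ stop decaying exactly at the upper critical dimensions predicted for the three transitions. In those dimensions a logarithmic gain in (\ref{treeBH}), like that of \cite{ADC}, would be needed. For finite $U$ at the tip of a Mott lobe or at positive temperature, Theorem \ref{BH} and Proposition \ref{crit} apply, but we lack the two-point estimate (\ref{IR}).
\end{remark}

\end{document}
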